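\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\spn}[1]{\langle #1\rangle}
\renewcommand{\labelenumi}{(\alph{enumi})}

\title{On the triangular decomposition of flat systems with two inputs --
a necessary and sufficient condition, and flat outputs of unbounded order}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The implicit triangular form of Sch\"oberl and Schlacher is a sufficient
condition for 1-flatness. For systems with two inputs we extend it to a
necessary and sufficient condition for flatness of any order. Only one further
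operation is needed, the exchange of the two rulings of a quadric. We use this
result to show that the system $\dot x_1=u_1$, $\dot x_2=x_3(u_1+u_2)$,
$\dot x_3=u_2(u_1+cu_2)$ is flat if and only if $c$ is an integer, and that the
least order of a flat output is then $|2c-1|$. Hence the number of input
derivatives needed in a flat output cannot be bounded in terms of the numbers of
states and inputs. The example also disproves a conjecture of Avanessoff and
Pomet, although their prediction of non-flatness is confirmed in the generic
case.
\end{abstract}

\section{Introduction}

The trajectories of a flat system \cite{FLMR} can be recovered without
integration from an output and finitely many of its time derivatives. A main
obstacle to testing this property is that the output may involve derivatives of
the input. A system is called \emph{$k$-flat} if it has a flat output depending
on $x,u,\dots,u^{(k-1)}$. Whether $k$ can be bounded in terms of the numbers of
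states and inputs is a long-standing question, see \cite{Open,MMR,AP,GKSno}. We
consider systems with two inputs, the first case in which it arises.

Sch\"oberl and Schlacher \cite{SS} proved that a system is 1-flat if successive
reductions of its Pfaffian representation bring it to an implicit triangular
form. Much more is now known for two inputs. A 1-flat system is linearizable by
prolongations of one input \cite{GKSlin}, and a 0-flat control-affine system has
a triangular form after prolongations \cite{HGS}. Linearizability by an
endogenous feedback of dimension at most two can be tested \cite{GKStest}, and
there are conditions for any fixed number of prolongations \cite{CH}. Flatness is
equivalent to linearizability by successive one-fold prolongations \cite{NRL},
with no bound on the dimensions that occur. A flat system that is not 1-flat was
found in \cite{GKSno}. Pomet \cite{Pomet} determined the 1-flat control-affine
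systems with four states. Avanessoff and Pomet \cite{AP} conjectured that the
remaining ones admit no parameterization of any order, and they excluded low
orders.

We add to the reductions of \cite{SS} one step, the \emph{exchange}, which leaves
the dimension unchanged. The resulting decomposition exists if and only if the
system is flat (Theorem~\ref{thm:main}). As no assumption on the order is made,
this can be used to exclude flat outputs of all orders at once. We obtain a
family of flat systems with three states whose least orders are unbounded
(Theorem~\ref{thm:family}). This answers the above question in the negative and
refutes the conjecture of \cite{AP}. We also show that generic control-affine
systems with four states are not flat (Proposition~\ref{prop:generic}), and that
the condition of \cite{SS} alone is not necessary even for 1-flatness
(Example~\ref{ex:converse}).

Several of our tools are known. Differentiation with respect to the highest
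derivative in a parameterization goes back to Hilbert \cite{Hilbert}. It gives
the ruled manifold criterion \cite{Sluis,Rouchon} and is also the method of
\cite{AP}. The idea of reducing a system along rulings comes from
\cite{SS07,SS}, and the differential difference is used as in
\cite{GKSlin,GKStest}. The main new ingredients are
Propositions~\ref{prop:rigid} and~\ref{prop:unique}.

\textit{Notation:} All data are smooth and time-invariant. We work on an open
subset of the jet space with coordinates $(x,u,\dot u,\dots)$ and shrink it
whenever convenient. Thus ranks are constant, and a function vanishes identically
or nowhere. A function has \emph{order} at most $k$ if it depends only on
$x,u,\dots,u^{(k-1)}$. A \emph{flat output} is a pair $y=(y_1,y_2)$ such that
the $y_j^{(i)}$ are independent and $x,u$ are functions of finitely many of them.
``Flat'' means flat on some nonempty open set, so our negative results hold on
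every open set. We write $\spn{\cdot}$ for a span and
$\Delta'=\Delta+[\Delta,\Delta]$ for a distribution $\Delta$. A variable used as
a subscript denotes a partial derivative.

\section{The triangular form and the exchange of rulings}

Consider a system
\begin{equation}\label{eq:sys}
\dot x=F(x,u),\qquad x\in\mathbb R^n,\quad u\in\mathbb R^2,\quad
\operatorname{rank}\partial_uF=2 .
\end{equation}
We call $n$ its \emph{dimension} and the image of $F(x,\cdot)$ its
\emph{velocity surface} at $x$. The system is \emph{affine} if these surfaces are
open parts of planes. After an input transformation it then reads
\begin{equation}\label{eq:aff}
\dot x=f(x)+u_1g_1(x)+u_2g_2(x),\qquad \Delta=\spn{g_1,g_2}.
\end{equation}
In the language of \cite{SS} this is a Pfaffian system with vertical annihilator
$\Delta$. We denote by $Z_0$ the affine system with state $(x,u)$ and input
$\dot u$ associated with \eqref{eq:sys}. Two operations will be used.

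\emph{Quotient.} Let $Z$ be affine and let $\mathcal F\subset\Delta$ be a nonzero
involutive distribution. In coordinates $(z,\hat z)$ with
$\mathcal F=\spn{\partial_{\hat z}}$ the derivative of $\hat z$ is free and
$\dot z=\tilde F(z,\hat z,v)$, where $\dim\hat z+\dim v=2$. If
$\partial_{(\hat z,v)}\tilde F$ has rank two, this is a system $Z/\mathcal F$
with state $z$ and input $(\hat z,v)$.

\emph{Prolongation along a ruling.} A \emph{ruling} of a system $Z$ is a function
$\lambda$ belonging to an input $(\lambda,v)$ for which
$\dot x=f(x,\lambda)+vg(x,\lambda)$. It labels a family of straight lines on each
velocity surface, and rulings with the same lines are identified. The affine
system with state $(x,\lambda)$ and input $(\dot\lambda,v)$ is denoted by
$Z^\lambda$.

Both operations only change the coordinates of the jet space, so they preserve
flat outputs. For a line field $\ell=\spn{\partial_{\hat z}}$, the function
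$\hat z$ is a ruling of $Z/\ell$, and $(Z/\ell)^{\hat z}=Z$.

\begin{defn}
Let $Z$ be affine. A \emph{reduction} replaces $Z$ by a quotient $Z/\mathcal F$
which is again affine. An \emph{exchange} replaces $Z$ by $(Z/\ell)^\lambda$,
where $\ell=\spn{\partial_{\hat z}}\subset\Delta$ is a line field, $Z/\ell$ is
not affine, and $\lambda$ is a ruling of $Z/\ell$ different from $\hat z$.
\end{defn}

It is classical that a non-planar surface with two rulings is part of a
hyperbolic paraboloid or of a one-sheeted hyperboloid. We call these surfaces
\emph{quadrics}. An exchange thus passes from one ruling of a quadric to the
other.

If $\Delta$ is not involutive, then $Z/\ell$ exists for every line field
$\ell\subset\Delta$, and
\begin{equation}\label{eq:crit}
Z/\ell\text{ is affine}\iff[\ell,\Delta']\subset\Delta'\ \text{ and }\
[\ell,f]\subset\Delta' .
\end{equation}
Indeed, the right side says that $f+\Delta'$ projects to a field of planes.
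Conversely, the planes of an affine quotient pull back to $f+E$, where
$E\supset\Delta$ has rank three and contains $[\ell,E]$ and $[\ell,f]$. This
forces $E=\Delta'$.

The implicit triangular form of \cite{SS} consists of coordinates
$(z^0,\dots,z^N)$ on the $(x,u)$-space in which \eqref{eq:sys} becomes
\begin{equation}\label{eq:tri}
\Xi^i:\quad\sum_{j<i}a^i_j(z^0,\dots,z^i)\,\dot z^j=b^i(z^0,\dots,z^i),
\qquad i=1,\dots,N,
\end{equation}
where the Jacobian of $\Xi^i$ with respect to $z^i$ is square and regular. We
have collected both components of the flat output in $z^0$, which loses no
generality.

\begin{lem}\label{lem:tri}
The system \eqref{eq:sys} admits the form \eqref{eq:tri} if and only if $Z_0$ can
be brought to dimension two by reductions alone.
\end{lem}

\begin{proof}
The blocks $\Xi^1,\dots,\Xi^i$ form an affine system in $(z^0,\dots,z^i)$ whose
distribution contains $\partial_{z^i}$. By the implicit function theorem, its
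quotient is the affine system $\Xi^1,\dots,\Xi^{i-1}$. Conversely, in a reduction
the equations of $Z$ do not contain the derivative of $\hat z$. They consist of
those of $Z/\mathcal F$ and $\dim\hat z$ further ones. By the rank condition the
latter have a regular Jacobian with respect to $\hat z$, so they form one block.
\end{proof}

\begin{thm}[a necessary and sufficient condition]\label{thm:main}
The system \eqref{eq:sys} is flat if and only if $Z_0$ can be brought to
dimension two by finitely many reductions and exchanges.
\end{thm}

Sufficiency is clear, since the state of a system of dimension two is a flat
output. Necessity is proved in Sections~\ref{sec:dir} and~\ref{sec:constr}. Note
that the dimension never exceeds $n+2$, whatever the order of the flat output.

\subsection{A motivating example}\label{sec:mot}

For $c\in\mathbb R$ consider, on $x_3\neq0$, the system
\begin{equation}\label{eq:family}
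\Sigma_c:\qquad \dot x_1=u_1,\qquad \dot x_2=x_3(u_1+u_2),\qquad
\dot x_3=u_2(u_1+cu_2).
\end{equation}

\begin{thm}\label{thm:family}
$\Sigma_c$ is $k$-flat if and only if $c$ is an integer and $|2c-1|\le k$.
\end{thm}

Here we construct the flat outputs. The converse is proved in
Section~\ref{sec:revisit}.

The systems $\Sigma_0$ and $\Sigma_1$ are 1-flat, with
\begin{align*}
c=0:&\quad y=\Big(x_1,\;x_2-\frac{x_3^2}{2u_1}\Big),&
\dot y_2&=x_3\dot y_1+\frac{x_3^2\,\ddot y_1}{2\dot y_1^2},\\
c=1:&\quad y=\Big(x_2,\;x_1+\frac{x_3}{2(u_1+u_2)}\Big),&
\dot y_2&=\frac{\dot y_1}{x_3}-\frac{x_3^2\,\ddot y_1}{2\dot y_1^2}.
\end{align*}
In each case the last equation determines $x_3$, and the other variables follow.

The velocity surfaces of $\Sigma_c$ are paraboloids with the rulings $u_2$ and
$u_1+cu_2$. With $z=x_3$ and $w=u_2$, the prolongation along the first one is
\begin{equation}\label{eq:Nc}
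N_c:\qquad \dot x_2-z\dot x_1=zw,\qquad \dot z-w\dot x_1=cw^2 .
\end{equation}
For $c\ne0,1$ the linear substitution
\begin{equation}\label{eq:par}
\tilde x=\big((c-1)x_1,\;c^2(1-c)x_2,\;c(1-c)x_3\big),\qquad
\tilde u=\big((c-1)u_1,\;u_1+cu_2\big)
\end{equation}
turns $\Sigma_c$ into $\Sigma_{1-c}$. Hence the exchange along $\partial_w$ leads
from $N_c$ to $N_{1-c}$.

There is a second exchange. The three coefficients of the polynomial
$P(s)=x_2+z(s-x_1)+\frac w2(s-x_1)^2$ are first integrals of
$g_1=\partial_{x_1}+z\partial_{x_2}+w\partial_z$. The equations \eqref{eq:Nc}
say that the quadratic polynomial $Q=\dot P-wP_s$ vanishes at $s=x_1$ with slope
$(c-1)w^2$. So the velocity surfaces of $N_c/\spn{g_1}$ are given by
$\operatorname{disc}Q=(c-1)^2w^4$, and for $c\neq1$ they are hyperboloids. At its
other root $Q$ has the opposite slope. Therefore the exchange along $g_1$ leads
from $N_c$ to $N_{2-c}$. Explicitly,
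\begin{equation}\label{eq:hyp}
\tilde x_1=x_1+\varepsilon,\quad
\tilde x_2=x_2+z\varepsilon+\tfrac12w\varepsilon^2,\quad
\tilde z=z+w\varepsilon,\quad \tilde w=w,\qquad
\varepsilon=-\frac{2(c-1)w^2}{\dot w}.
\end{equation}
This map is birational on the jet space. For $\Sigma_c$, the new state
$(\tilde x_1,\tilde x_2,\tilde z)$ has order two and the new input has order
three. Thus $\Sigma_c$ is $(k+2)$-flat if $\Sigma_{2-c}$ is $k$-flat. Using
\eqref{eq:hyp} for $c\ge2$ and \eqref{eq:par} for $c\le-1$, induction shows that
$\Sigma_c$ is $|2c-1|$-flat for every integer $c$.

\section{The direction of a flat output}\label{sec:dir}

\subsection{The differential difference}

Let $Z$ be a system of dimension $n$ with state $x$, and fix a flat output $y$.
Let $y_j^{(r_j)}$ be the highest derivative of $y_j$ on which $x$ depends. Both
components occur, since every function can be expressed by $x$ and its
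derivatives. The \emph{differential difference} is
\[
d=d(Z)=r_1+r_2+2-n\ \ge0 .
\]
If $d=0$, then $Z$ is a Brunovsk\'y form in the coordinates $y_j^{(i)}$,
$i\le r_j$. In particular, it is affine with involutive $\Delta$.

Put $\eta_k=\partial/\partial y_1^{(r_1+k)}$, and $\eta_k=0$ if $r_1+k<0$. These
vector fields commute, and
\begin{equation}\label{eq:shift}
\eta_k\dot\varphi=\tfrac{\dd}{\dd t}(\eta_k\varphi)+\eta_{k-1}\varphi
\end{equation}
for every function $\varphi$. Hence $\eta_kx^{(k)}=\eta_0x\neq0$ for $k\ge0$,
and $\eta_k$ annihilates all functions of order less than $k$.

\begin{lem}[cf.\ \cite{GKSlin}]
If $d>0$, the vectors $\partial x/\partial y_1^{(r_1)}$ and
$\partial x/\partial y_2^{(r_2)}$ span the same line.
\end{lem}

\begin{proof}
Let $\mathcal X_a=\spn{\dd x,\dots,\dd x^{(a)}}$ and
$\mathcal Y_a=\spn{\dd y_j^{(i)}:i\le r_j+a}$. Then $\mathcal X_a$ has
codimension $d$ in $\mathcal Y_a$. If the two vectors were independent, we would
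have $\mathcal Y_a=\mathcal X_a+\mathcal Y_{a-1}$ for all $a\ge1$, and so
$\mathcal Y_a=\mathcal X_a+\mathcal Y_0$. But $\mathcal Y_0\subset\mathcal X_a$
for large $a$, which gives $d=0$.
\end{proof}

We call this line $\ell$ the \emph{direction} of $y$ in $Z$. A priori it is a
function on the jet space, of any order.

\begin{lem}\label{lem:steps}
Let $d>0$, and let $y$ have order at most $k$ for $Z$.
\begin{enumerate}
\item If $Z$ is not affine, it has a ruling $\lambda$ whose lines have the
direction $\ell$, and $d(Z^\lambda)=d-1$. If $k\ge1$, then $y$ has order at most
$k-1$ for $Z^\lambda$.
\item If $Z$ is affine, $\ell$ depends only on $x$, and $Z/\ell$ exists, then
$d(Z/\ell)=d-1$, and $y$ has order at most $k$ for $Z/\ell$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) If only $y_j^{(r_j+1)}$ varies, then $x$ is fixed and $\dot x$ moves on a
straight line with direction $\ell$. So $\ell$ is a null direction of the second
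fundamental form of the velocity surface. This form is nonzero and has at most
two null directions. Hence $\ell$ is a function of $(x,u)$, and its integral
curves define a ruling $\lambda$. As $\lambda$ does not depend on
$y_j^{(r_j+1)}$, the numbers $r_j$ are the same for $Z^\lambda$, and $d$ drops by
one. Now $y$ depends on $v^{(k-1)}$ and on functions of order at most $k-1$ for
$Z^\lambda$. The field $\eta_k$ annihilates these functions and $y$, while
$\eta_kv^{(k-1)}=\eta_1v\ne0$. So $v^{(k-1)}$ does not occur in $y$.

(b) Write $x=(z,\hat z)$ with $\ell=\spn{\partial_{\hat z}}$. Then $z$ does not
depend on $y_j^{(r_j)}$, and $x$ is a function of $(z,\dot z)$. So both $r_j$
drop by exactly one, and so does $d$. In particular $r_1\ge1$. The field $\eta_k$
annihilates $y$ and the functions of order at most $k$ for $Z/\ell$, but not
$\hat z^{(k)}$. So $\hat z^{(k)}$ does not occur in $y$.
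\end{proof}

\subsection{An identity for affine systems}

Lemma~\ref{lem:steps}(a) is the ruled manifold criterion. It says nothing about
affine systems, because a plane contains lines in every direction. To find a
substitute we use the relation $[\eta_0,\eta_{-1}]=0$.

Let $Z$ be given by \eqref{eq:aff}, with $d>0$. Since
$\eta_0x=\eta_1\dot x\in\Delta$, we may number the inputs so that
\[
\eta_0x=\alpha g,\qquad g=g_1+\kappa g_2,\qquad
\eta_1u=\alpha\,(1,\kappa),\qquad\alpha\ne0 .
\]
Let $\mathcal A$ be the algebra of functions annihilated by all $\eta_k$ with
$k\ge1$. It contains $x$, $\alpha$, $\kappa$ and $h=u_2-\kappa u_1$. By
\eqref{eq:shift}, the formulas
\[
\nabla\varphi=\alpha^{-1}\eta_0\varphi,\qquad
\delta\varphi=\dot\varphi-u_1\nabla\varphi
\]
define derivations of $\mathcal A$, with $\nabla x=g$ and $\delta x=f+hg_2$. Put
\[
g_3=[g_1,g_2],\qquad b=[g,f]+hg_3 .
\]
Here and in \eqref{eq:key}, $\kappa$ and $h$ are held constant in Lie brackets on
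the state space.

\begin{lem}
We have
\begin{equation}\label{eq:key}
[g,b]+(\nabla\kappa)\,[g_2,f]+(2\nabla h-\delta\kappa)\,g_3\in\Delta+\spn b .
\end{equation}
\end{lem}

\begin{proof}
Let $\nu=[\nabla,\delta]$. Inserting
$\dot\varphi=\delta\varphi+u_1\nabla\varphi$ in \eqref{eq:shift} with $k=0$ gives
$\eta_{-1}=\alpha\nu+\beta\nabla$ on $\mathcal A$, where
$\beta=\eta_0u_1-\dot\alpha$. Applying this to $x$ shows that
$\beta\in\mathcal A$. From $[\eta_0,\eta_{-1}]=0$ we conclude that
$[\nabla,\nu]$ is a linear combination of $\nabla$ and $\nu$. With
$\tau=\nabla h-\delta\kappa$, the chain rule gives
\begin{align*}
\nu x&=\nabla(f+hg_2)-\delta g=b+\tau g_2,\\
[\nabla,\nu]x&=\nabla(b+\tau g_2)-\nu g
=[g,b]+(\nabla\kappa)[g_2,f]+(\tau+\nabla h)g_3+(\nabla\tau-\nu\kappa)g_2 .
\end{align*}
The second vector lies in $\spn{g,\,b+\tau g_2}$, which proves \eqref{eq:key}.
\end{proof}

Suppose now that $\kappa$ has order exactly $p\ge1$, and put
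$h_i=u_2^{(i)}-\kappa u_1^{(i)}$, so that $h_0=h$. Then $\eta_kh_i=0$ for $k>i$.
On functions of order at most $p$, the field $\eta_p$ acts as
$\alpha(\partial/\partial u_1^{(p-1)}+\kappa\,\partial/\partial u_2^{(p-1)})$.
Since it annihilates $\kappa$, the function $\kappa$ depends on $u_2^{(p-1)}$.
Therefore
\begin{equation}\label{eq:xbar}
\bar x=\big(x,\ \kappa,\ u_1,\dots,u_1^{(p-2)},\ h_0,\dots,h_{p-2}\big)
\end{equation}
and $u_1^{(p-1)}$ are coordinates for the functions of order at most $p$, and
$\dot\kappa$ is independent of them. As $\eta_ph_{p-1}=0$, the function $h_{p-1}$
depends only on $\bar x$.

For $p=1$ this means that $h=h(x,\kappa)$, so $\kappa$ is a ruling. We obtain the
affine system
\begin{equation}\label{eq:Zbar}
Z^\kappa:\quad\dot x=f+h(x,\kappa)g_2+u_1g,\qquad
\bar\Delta=\spn{g,\partial_\kappa},\qquad
\bar\Delta'=\Delta+\spn{\partial_\kappa}.
\end{equation}
Since $\kappa$ is a function of $x$ and $\eta_0x$, the $r_j$ are unchanged and
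$d(Z^\kappa)=d-1$.

\subsection{The direction depends only on the state}

We call an affine system \emph{regular} if the two vectors
$[g_i,f+u_1g_1+u_2g_2]$ are independent modulo $\Delta$ for generic constant $u$.
All quotients of a regular system exist. If $\Delta$ is not involutive, expanding
the wedge product of the two vectors in $u$ shows that
\begin{equation}\label{eq:reg}
Z\text{ is regular}\iff[f,\Delta]\not\subset\Delta' .
\end{equation}

\begin{prop}\label{prop:rigid}
Let $Z$ be affine and regular, with $\Delta$ not involutive. Then the direction
of every flat output depends only on the state.
\end{prop}

\begin{proof}
We use induction on $d$. The case $d=0$ does not occur. Assume that $\kappa$ has
order $p\ge1$. If $b\in\Delta'$, then $[g_1,f]+\kappa[g_2,f]\in\Delta'$, and by
\eqref{eq:reg} this determines $\kappa$ as a function of $x$. Hence
$g_1,g_2,g_3,b$ are independent. Choose a covector, depending on $(x,\kappa,h)$,
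which annihilates $g_1,g_2,b$ and is one on $g_3$. Then \eqref{eq:key} becomes
\begin{equation}\label{eq:E}
2\nabla h-\delta\kappa=\chi\sigma+\chi_0,\qquad\sigma=\nabla\kappa,
\end{equation}
where $\chi$ and $\chi_0$ are functions of $(x,\kappa,h)$.

\emph{The case $p=1$.} In \eqref{eq:Zbar} the distribution $\bar\Delta$ is not
involutive. The bracket of $g$ with the drift is congruent to $b$ modulo
$\bar\Delta'$, so $Z^\kappa$ is regular. By induction its direction
$\spn{g+\sigma\partial_\kappa}$ depends only on $(x,\kappa)$. Thus $\sigma$ and
$\nabla h$ are functions of $(x,\kappa)$. By \eqref{eq:E}, so is
$\delta\kappa=\dot\kappa-u_1\sigma$. This is impossible, because $\dot\kappa$ is
independent of $(x,\kappa,u_1)$.

\emph{The case $p\ge2$.} From $h_{i+1}=\dot h_i+\dot\kappa u_1^{(i)}$,
\eqref{eq:shift} and $\eta_1\dot\kappa=\alpha\sigma$ we obtain
\[
\alpha^{-1}\eta_ih_i=\nabla h+\sigma u_1+i\dot\kappa,\qquad i\ge1 .
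\]
Let $T$ be this expression for $i=p-1$. In the coordinates \eqref{eq:xbar} it
equals $\partial h_{p-1}/\partial u_1^{(p-2)}$, so it is a function of $\bar x$.
Moreover,
\begin{equation}\label{eq:T}
\eta_ih_i=\alpha\big(T-(p-1-i)\dot\kappa\big)\quad(i\ge1),\qquad
\eta_1T=\alpha p\sigma,\qquad \eta_kT=0\quad(k\ge2).
\end{equation}

We claim that $T$ depends only on $x,\kappa,h,u_1,h_1$, with $h_1$ absent if
$p=2$. Suppose that $T$ involves $u_1^{(i)}$ and $h_i$ only for $i\le m$, where
$1\le m\le p-2$. Then $\eta_{m+1}T=0$ shows that $u_1^{(m)}$ does not occur. If
$m\ge2$, the equation $\eta_mT=0$ reads
\[
\frac{\partial T}{\partial u_1^{(m-1)}}
+\frac{\partial T}{\partial h_m}\big(T-(p-1-m)\dot\kappa\big)=0 .
\]
The coefficient of $\dot\kappa$ must vanish, so $h_m$ does not occur either.
Descending induction on $m$ proves the claim.

The middle equation of \eqref{eq:T} and equation \eqref{eq:E} now take the form
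\[
p\sigma=T_{u_1}+T_{h_1}\big(T-(p-2)\dot\kappa\big),\qquad
(u_1+\chi)\sigma=2T-\chi_0-(2p-1)\dot\kappa .
\]
We eliminate $\sigma$ and compare coefficients with respect to $\dot\kappa$:
\[
(p-2)(u_1+\chi)T_{h_1}=p(2p-1),\qquad
(u_1+\chi)(T_{u_1}+TT_{h_1})=p(2T-\chi_0).
\]
The first equation excludes $p=2$. For $p\ge3$ it gives $T_{h_1}=C/(u_1+\chi)$
with $C=p(2p-1)/(p-2)\neq0$. Differentiating the second with respect to $h_1$
then gives $C^2-C=2pC$, so $C=2p+1$. The two values of $C$ agree only for $p=-1$,
a contradiction.
\end{proof}

\section{Construction of the decomposition}\label{sec:constr}

We first treat the systems that are not regular. They behave like single-input or
driftless systems, and the next lemma is a variant of the results in
\cite{Cartan,MR}.

\begin{lem}\label{lem:nonreg}
A flat affine system of dimension $n\ge3$ which is not regular admits a
reduction.
\end{lem}

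\begin{proof}
If $\Delta$ is involutive, choose coordinates $(z,v_1,v_2)$ with
$\Delta=\spn{\partial_{v_1},\partial_{v_2}}$. Then $\dot z=\tilde F(z,v)$ with
$\operatorname{rank}\partial_v\tilde F\le1$. Let $y_j^{(r)}$ be the highest
derivative of some $y_j$ occurring in $z$. Then $\dot z$ is a non-constant affine
function of $y_j^{(r+1)}$. So the rank is one and $\tilde F(z,\cdot)$ describes a
straight line. After a change of $v$ we have $\dot z=f(z)+v_1g(z)$, and
$Z/\spn{\partial_{v_1}}$ is affine.

Let $\Delta$ be non-involutive. Then $[f,\Delta]\subset\Delta'$ by
\eqref{eq:reg}. Adding a suitable section of $\Delta$ to $f$, we achieve
$[f,\Delta]\subset\Delta$, and hence $[f,\Delta']\subset\Delta'$. We claim that
the rank grows by at most one at each step of the flag
$\Delta\subset\Delta'\subset\Delta''\subset\cdots$. Then the map
$[\,\cdot\,,g_3]:\Delta\to\Delta''/\Delta'$ has a nonzero kernel, and
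\eqref{eq:crit} provides a reduction.

We prove the claim by induction on $d$, which is positive. We may assume that
$\Delta'$ is not involutive. If $h=0$, then $\kappa=u_2/u_1$ has order one. The
system \eqref{eq:Zbar} is non-involutive and not regular, and its difference is
$d-1$. From $\bar\Delta'$ on, its flag is the preimage of the flag of $\Delta$,
so the claim follows.

If $h\ne0$, then $\Delta+\spn b=\Delta'$, and \eqref{eq:key} gives
$[g,g_3]\in\Delta'$. So $\ell$ is the kernel mentioned above and depends only on
$x$. By \eqref{eq:crit}, $Z/\ell$ is affine with the non-involutive distribution
$\Delta'/\ell$. It is not regular, since $[f,\Delta']\subset\Delta'$. Its
difference is $d-1$, and the claim follows again.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Fix a flat output, and let $Z$ be an affine system of dimension at least three
obtained from $Z_0$ by previous steps. There are three cases.
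\begin{enumerate}
\item $Z$ is not regular. Then Lemma~\ref{lem:nonreg} gives a reduction.
\item $Z$ is regular and $\Delta$ is involutive. If $Z/\Delta$ is affine, this is
a reduction. Otherwise $Z/\Delta$ has a ruling $\lambda$ by
Lemma~\ref{lem:steps}(a). The affine system $(Z/\Delta)^\lambda$ is the quotient
of $Z$ by $\Delta\cap\ker\dd\lambda$, so it is obtained by a reduction.
\item $Z$ is regular and $\Delta$ is not involutive. By
Proposition~\ref{prop:rigid} the direction $\ell$ is a line field on the state
space. If $Z/\ell$ is affine, this is a reduction. Otherwise
Lemma~\ref{lem:steps} gives a ruling $\lambda$ of $Z/\ell$ with
$d((Z/\ell)^\lambda)=d(Z)-2$. It cannot be the ruling that leads back to $Z$, so
we have an exchange.
\end{enumerate}
Each reduction lowers the dimension. Each exchange keeps the dimension and lowers
$d$. Hence dimension two is reached after finitely many steps.
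\end{proof}

\section{Examples}

We first describe the exchanges in dimension four. We then complete the proof of
Theorem~\ref{thm:family} and give two further applications.

\subsection{Systems of dimension four}\label{sec:four}

Consider a system $Z$ with state $(x_1,x_2,z,w)$ of the form
\begin{equation}\label{eq:engel}
\dot x_2-z\dot x_1=H,\qquad\dot z-w\dot x_1=\Phi,\qquad H_w\neq0,
\end{equation}
where $H$ and $\Phi$ are functions of the state. Here
$g_1=\partial_{x_1}+z\partial_{x_2}+w\partial_z$, $g_2=\partial_w$ and
$f=H\partial_{x_2}+\Phi\partial_z$. The distribution $\Delta'$ is the kernel of
$\theta=\dd x_2-z\,\dd x_1$. The only line field $\ell\subset\Delta$ with
$[\ell,\Delta']\subset\Delta'$ is $\spn{\partial_w}$, and
$\theta([\partial_w,f])=H_w\ne0$. So $Z$ is regular, and by \eqref{eq:crit} it
admits no reduction. If $Z$ is flat, case (c) above therefore yields an exchange.

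In $Z/\spn{\partial_w}$ the lines $w=\mathrm{const}$ lie in the parallel planes
$\theta(\dot x)=H$. So a quadric velocity surface is a paraboloid. Its equation
is $\theta(\dot x)A(\dot x)+B(\dot x)=0$ with affine functions $A$ and $B$.
Hence the slope $w$ is then a linear fractional function of $H$.

Every other line field is spanned by some $e=g_1+\kappa\partial_w$. We write
$\varphi'=e(\varphi)$ for functions $\varphi$. The fields $\partial_w$,
$[e,\partial_w]$, $[e,[e,\partial_w]]$ are independent modulo $e$, so the lines
in the quotient are not parallel to a fixed plane. A quadric velocity surface is
therefore a hyperboloid.

Assume that this is the case, and let $M$ be the state space of $Z/\spn e$. Let
the vector field $W$ on $M$ give the centres of the hyperboloids. There is a
frame $V_0,V_1,V_2$ on $M$ such that the two rulings are
\begin{equation}\label{eq:rulings}
W\pm V_\xi+\mathbb RV,\qquad V=V_0+\xi V_1+\xi^2V_2 ,
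\end{equation}
with the plus sign belonging to $Z$. Thus $\xi$ is a fibre coordinate over $M$,
and
\[
e=\xi'\partial_\xi,\qquad\Delta=\spn{V,\partial_\xi},\qquad
f\equiv W+V_\xi\pmod\Delta .
\]
This form is preserved by linear fractional changes $\xi\mapsto\tilde\xi$ with
coefficients depending on the point of $M$, if $V$ is multiplied by
$\partial\tilde\xi/\partial\xi$.

Let $\omega^0,\omega^1,\omega^2$ be the dual coframe and
$\vartheta=\frac12(\omega^2-2\xi\omega^1+\xi^2\omega^0)$. Then
$(\vartheta_{\xi\xi},-\vartheta_\xi,\vartheta)$ is dual to
$(V,V_\xi,V_{\xi\xi})$, and $\theta=\rho\vartheta$ for some function $\rho$. Put
\[
q_2=\vartheta(W),\qquad q_4=\vartheta([V,W]),\qquad\mu=\rho\xi' .
\]
The first two are polynomials in $\xi$ of degrees at most $2$ and $4$. We claim
that
\begin{equation}\label{eq:basic}
H=\rho q_2,\qquad\mu=H'-\Phi,\qquad3\mu'=\kappa_w\mu,\qquad q_4=\xi'^2H_w .
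\end{equation}
The first formula is $\theta(f)=\rho\vartheta(f)$. The second follows by
evaluating $L_e\theta=\dd z-w\,\dd x_1=\rho'\vartheta+\mu\vartheta_\xi$ on $f$.
Next, $L_e^2\theta=\dd w-\kappa\,\dd x_1$. The form
$\theta\wedge L_e\theta\wedge L_e^2\theta$ is a constant multiple of
$\mu^3\omega^0\wedge\omega^1\wedge\omega^2$, and $L_e$ multiplies it by
$\kappa_w$. This is the third formula. Finally,
\[
\hat V=V-\vartheta([V,V_\xi])\,\partial_\xi
\]
satisfies $[\hat V,\Delta']\subset\Delta'$, so it is a multiple of $\partial_w$.
Evaluating $L_e^2\theta$ on it gives $\hat V=\rho\xi'^2\partial_w$. Since
$\vartheta([\hat V,f])=q_4$, the fourth formula follows.

\subsection{The motivating example continued}\label{sec:revisit}

We show that $N_c$ has no exchanges other than those of Section~\ref{sec:mot}.

\begin{prop}\label{prop:unique}
Let $c\neq0,1$. If the velocity surfaces of $N_c/\spn{g_1+\kappa\partial_w}$ are
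hyperboloids, then $\kappa=0$.
\end{prop}

\begin{proof}
We have $H=zw$ and $\Phi=cw^2$, and we may assume $zw\neq0$. Put
\[
\gamma=c-1,\qquad R=w^2/z,\qquad\phi=z\kappa/w^2,\qquad\psi=z\xi'/w .
\]
From \eqref{eq:basic} and $R'/R=(2\phi-1)w/z$ we get
\begin{equation}\label{eq:rel}
\frac{\mu}{w^2}=\phi-\gamma=\frac{\psi}{q_2},\qquad q_4=R\psi^2,\qquad
\frac{R_\xi}{R}=\frac2{q_2}+\frac{2\gamma-1}{\psi}.
\end{equation}

\emph{Step 1: it suffices to show that $\psi/q_2$ does not depend on $\xi$.}
In that case $\phi'=0$, so $\mu'/\mu=2\kappa/w$, and \eqref{eq:basic} gives
$w\kappa_w=6\kappa$. Hence $\phi=A(x_1,x_2,z)w^4$. Now $\phi'$ is a polynomial in
$w$ in which $w^9$ has the coefficient $4A^2/z$. So $A=0$ and $\kappa=0$.

\emph{Step 2: a third polynomial.} The fields $X=g_1+\gamma R\,\partial_w$ and
$Y=f+2c\gamma wR\,\partial_w$ satisfy
\begin{equation}\label{eq:XY}
[X,Y]=c\gamma(2\gamma-1)R^2\,\partial_w .
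\end{equation}
We compute the same bracket in terms of $\xi$. The field $[V,W+V_\xi]$ has degree
at most two in $\xi$, so
\begin{equation}\label{eq:p}
[V,W+V_\xi]=p_2V+p_3V_\xi-p_4V_{\xi\xi}
\end{equation}
with polynomials $p_i$ of degree at most $i$. For $\hat X=V+p_4\partial_\xi$ and
$\hat Y=W+V_\xi+p_3\partial_\xi$ we find
\[
[\hat X,\hat Y]=p_2\hat X+q_6\partial_\xi,\qquad
q_6=\hat Xp_3-\hat Yp_4-p_2p_4 ,
\]
and $q_6$ is a polynomial of degree at most six.

Both $X$ and $\hat X$ span the kernel of the linear form
$\vartheta([\,\cdot\,,f])$ on $\Delta$. This form is $q_4$ on $\hat V$ and one on
$\partial_\xi$. So $\hat X=\hat V-q_4\partial_\xi$, and applying $\dd x_1$ gives
$\hat X=-(q_4/\xi')X$. The field $\hat Y-Y$ and its bracket with $X$ both lie in
$\Delta$, so $\hat Y-Y$ is a multiple of $X$. Finally, $e=X+(\mu/z)\partial_w$
gives $\partial_w\equiv(z\xi'/\mu)\partial_\xi$ modulo $X$. Comparing the two
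brackets modulo $X$ and using \eqref{eq:rel}, we obtain
\begin{equation}\label{eq:q6}
q_6=-c\gamma(2\gamma-1)\,\frac{q_2\,q_4^2}{\psi^3}.
\end{equation}
After a linear fractional change of $\xi$ we may assume that $\deg q_2=2$ and
$\deg q_4=4$.

\emph{Step 3: the case $c\ne3/2$.} Fix a point of $M$. By \eqref{eq:rel},
\begin{equation}\label{eq:ode}
2\psi_\xi+\Big(\frac2{q_2}-\frac{\partial_\xi q_4}{q_4}\Big)\psi
=1-2\gamma\neq0 .
\end{equation}
By \eqref{eq:q6}, $\psi^3$ and hence $\psi_\xi/\psi$ are rational in $\xi$. Then
\eqref{eq:ode} shows that $\psi$ is rational, and both identities extend to
complex $\xi$. If $\psi$ grows like $\xi^m$ at infinity, \eqref{eq:ode} forces
$m\in\{1,2\}$. The value $m=1$ would give $\deg q_6=7$. So the orders of $\psi$
at the points of $\mathbb C$ add up to two.

Let $o$ and $i$ be the orders of $\psi$ and $q_4$ at such a point. The leading
term in \eqref{eq:ode} gives the following.
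\begin{itemize}
\item Where $q_2\ne0$, either $o=i=0$, or $o=1$ and $i\neq2$. In the second case
\eqref{eq:q6} requires $2i\ge3$, so $i\ge3$.
\item At a double zero of $q_2$ we have $o=2$.
\item At a simple zero of $q_2$ we have $o\le1$, and $o=i=0$ is impossible.
\end{itemize}
If $q_2$ has a double zero, it follows that $\psi$ is a constant multiple of
$q_2$. Suppose that $q_2$ has simple zeros and that $\psi$ vanishes at another
point. There is only one such point, as $i\geq3$ there. So the orders of $\psi$
at the zeros of $q_2$ are $1$ and $0$. At the first, \eqref{eq:q6} requires
$i\ge1$. This exhausts the zeros of $q_4$, so $o=i=0$ at the second, which is
impossible. Hence $\psi$ has simple zeros at the zeros of $q_2$ and no other
zeros or poles. Again $\psi/q_2$ does not depend on $\xi$.

\emph{Step 4: the case $c=3/2$.} Now $XR=0$ and $YR=\frac32R^2$. For
$L=\log|R|$ this and \eqref{eq:rel} give
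\[
L_\xi=2/q_2,\qquad VL=-2p_4/q_2,\qquad\hat YL=\tfrac32R .
\]
Differentiating the middle equation twice with respect to $\xi$ shows that
$V_\xi L$ and $V_{\xi\xi}L$ are rational in $\xi$. Hence so are $\hat YL$ and
$R$. By the first equation, $R=C\big((\xi-\xi_1)/(\xi-\xi_2)\big)^j$ with a
positive integer $j$ and real functions $C$ and $\xi_1\neq\xi_2$ on $M$. Then
$\hat YL$ has at most a simple pole at $\xi_2$, so $j=1$.

We may therefore take $\xi=R$ as the fibre coordinate. Then $q_2=2\xi$, that is
$W=-2V_1$, and $p_4=0$, $p_3=\frac32\xi^2$. Equation \eqref{eq:p} reads
\[
-[V_0,V_1]+2\xi[V_0,V_2]+3\xi^2[V_1,V_2]=p_2V+\tfrac32\xi^2V_\xi .
\]
Comparing coefficients gives $p_2=a-3\xi$ with a function $a$ on $M$, and
\[
[V_0,V_1]=-aV_0,\qquad[V_0,V_2]=\tfrac a2V_1-\tfrac32V_0,\qquad
[V_1,V_2]=\tfrac a3V_2-\tfrac12V_1 .
\]
The Jacobi identity yields $V_0a=V_2a=0$ and $V_1a=\frac43a^2$. Thus
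$0=[V_0,V_2]a=\frac23a^3$, so $a=0$. It follows that $q_4=\xi^3$ and
$\psi^2=\xi^2$. Hence $\psi/q_2=\pm\frac12$ is constant.
\end{proof}

\begin{proof}[End of the proof of Theorem~\ref{thm:family}]
A system of dimension three with quadric velocity surfaces is not 0-flat. Indeed,
it has $r_1+r_2=d+1\ge2$, say $r_1\ge1$. If $y=y(x)$, then $\eta_0y=0$ gives
$\ell=\ker\partial_xy$. The lines in Lemma~\ref{lem:steps}(a) would then be
parallel, which is not the case on a quadric. This settles $c=0$ and $c=1$.

Now let $c\ne0,1$, and let $y$ be a flat output of $\Sigma_c$ of order at most
$k$. By Lemma~\ref{lem:steps}(a) and \eqref{eq:par}, $y$ has order at most $k-1$
for $N_c$ or for $N_{1-c}$. From there we follow the construction of
Section~\ref{sec:constr}. For each system \eqref{eq:Nc} the step is an exchange
through a three-dimensional system with quadric velocity surfaces. By
Lemma~\ref{lem:steps} and the preceding paragraph, the order of $y$ is at least
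one before such an exchange, and the exchange lowers it. As long as the parameter
is not $0$ or $1$, Proposition~\ref{prop:unique} shows that the exchange replaces
$c$ by $1-c$ or by $2-c$. This cannot go on forever. So the parameter reaches $0$
or $1$, and $c$ is an integer.

In terms of $m=2c-1$ the moves are $m\mapsto-m$ and $m\mapsto2-m$, and they end
at $|m|=1$. The value $|m|$ decreases only in the second move with $m\ge3$. It
then decreases by two and $m$ becomes negative, so two such moves are never
consecutive. Hence at least $|2c-1|-2$ exchanges are needed, and
$k\ge1+(|2c-1|-2)+1=|2c-1|$.
\end{proof}

\begin{cor}
For systems with three states and two inputs the following holds.
\begin{enumerate}
\item There is no $k$ such that every flat system is $k$-flat, even if $F$ is a
polynomial of degree two.
\item Flatness cannot be characterized by finitely many polynomial equations and
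inequalities in $x$, $u$, $F$ and finitely many derivatives of $F$.
\item The conjecture of Avanessoff and Pomet \cite{AP} is false.
\end{enumerate}
\end{cor}

\begin{proof}
Part (a) is immediate. Part (b) holds because $\mathbb Z$ is not a semialgebraic
subset of $\mathbb R$. The conjecture concerns equations $\dot z=h+g\dot x_1$,
where $g$ and $h$ depend on $x_1,x_2,z$ and $\lambda=\dot x_2-z\dot x_1$, with
$g_\lambda\neq0$. It states that no parameterization exists if
$\dd\omega\wedge\omega\ne0$, where
\[
\omega=-2g_\lambda^2\,\dd x_1
+(g_{\lambda\lambda}h_\lambda-g_\lambda h_{\lambda\lambda})\,\theta
-g_{\lambda\lambda}(\dd z-g\,\dd x_1).
\]
The flat system $\Sigma_2$ has $g=\lambda/z$ and $h=2\lambda^2/z^2$. So $\omega$
is a nonzero multiple of the contact form $2\,\dd x_2-z\,\dd x_1$.
\end{proof}

\subsection{Two further examples}

By Engel's normal form, a generic affine system of dimension four can be written
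as \eqref{eq:engel} near a generic point. The next hypothesis is also generic. It
is the condition $S\neq0$ of \cite{AP}.

\begin{prop}\label{prop:generic}
If the Schwarzian derivative of $H$ with respect to $w$ does not vanish, then
\eqref{eq:engel} is not flat. In particular, the test case
$\dot z=x_2+(\dot x_2-z\dot x_1)^2\dot x_1$ of \cite{AP}, for which
$H=\pm\sqrt w$, is not flat.
\end{prop}

\begin{proof}
Suppose that the system is flat. Then there is an exchange which lowers $d$. As
$w$ is not linear fractional in $H$, this exchange passes through hyperboloids.
The new system is given by the minus sign in \eqref{eq:rulings}. Its distribution
is again $\spn{V,\partial_\xi}$, so it also has an Engel normal form. We show
that it satisfies the same hypotheses. The argument can then be repeated forever,
which contradicts $d\ge0$.

For either sign we have $L_{\hat V}\theta=0$ and $\hat VH=\rho q_4$. So
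$H_w\ne0$ means $q_4\ne0$. The function $\hat V\rho/\rho$ is determined by
$L_{\hat V}\vartheta$ and is polynomial in $\xi$. Hence the Schwarzian of $H$
along $\hat V$ is rational in $\xi$. Next, there is a relation
$[\hat V,[\hat V,\partial_\xi]]\equiv A[\hat V,\partial_\xi]+B\partial_\xi$
modulo $\hat V$, with $A,B$ polynomial in $\xi$. So
$w=\dd z(\partial_\xi)/\dd x_1(\partial_\xi)$ is a ratio of two solutions of
$\hat V^2\varphi=A\hat V\varphi+B\varphi$. Its Schwarzian along $\hat V$ is
therefore $\hat VA-\frac12A^2-2B$.

The difference of these two Schwarzians is $(\hat Vw)^2$ times the Schwarzian of
$H$ with respect to $w$. Like $q_4$, it is a rational function of $\xi$ which
does not depend on the sign. Both functions are nonzero for the first ruling, and
hence at generic points of the second.
\end{proof}

Finally, exchanges cannot be avoided even for 1-flat systems.

\begin{example}\label{ex:converse}
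Consider
\[
\dot x_1=x_4+2x_3u_1+\tfrac32u_1^2,\qquad\dot x_2=-x_3-u_1,\qquad
\dot x_3=u_2,\qquad\dot x_4=-u_1u_2 .
\]
For $y=(u_1,\,x_1+u_1x_2)$ we find $\ddot y_2=x_2\ddot y_1$. This determines
$x_2$, and then $x_1,x_3,x_4,u_2$ in turn. So the system is 1-flat.

The pair $(\dot x_1,\dot x_2)$ moves on a parabola with parameter $u_1$. Hence
the system is not affine, and $u_1$ is its only ruling. The only reduction of
$Z_0$ therefore leads to the system with state $(x,u_1)$, for which
\[
\Delta=\spn{\partial_{u_1},\ \partial_{x_3}-u_1\partial_{x_4}},\qquad
\Delta'=\spn{\partial_{u_1},\partial_{x_3},\partial_{x_4}} .
\]
The brackets of the two generators of $\Delta$ with the drift are
$(2x_3+3u_1)\partial_{x_1}-\partial_{x_2}$ and
$u_1\partial_{x_1}-\partial_{x_2}$. They are independent modulo $\Delta'$
wherever $x_3+u_1\ne0$. By \eqref{eq:crit} there is no further reduction, and by
Lemma~\ref{lem:tri} the system does not admit the form \eqref{eq:tri}.
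\end{example}

\section{Discussion}

For two inputs, the reductions of \cite{SS} together with the exchange of rulings
account for all flat systems. The number of reductions is at most $n$, whereas
the number of exchanges cannot be bounded, already for $n=3$. Theorem
\ref{thm:main} is thus a characterization and not a decision procedure. Finding
an exchange requires solving partial differential equations for a line field,
and we do not know whether one can always decide if a chain of exchanges ends.

Our results are local and hold at generic points. The negative statements concern
time-invariant flat outputs and do not cover non-invertible Monge
parameterizations. A corresponding decomposition for three or more inputs remains
open.

\end{document}
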